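\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tO}{\tilde{\Omega}}
\newcommand{\cO}{\overline{\Omega}}
\newcommand{\ctO}{\overline{\tilde{\Omega}}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Minimal Lagrangian diffeomorphisms between convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $n \geq 2$. We equip $\R^n \times \R^n$ with the Euclidean metric and the symplectic form $\sum_k dx_k \wedge dy_k$. A diffeomorphism $f: \Omega \to \tO$ between open subsets of $\R^n$ is called minimal Lagrangian if its graph
\[\Sigma = \{(x,f(x)): x \in \Omega\}\]
is Lagrangian and has vanishing mean curvature.

Brendle and Warren \cite{BW} constructed such a map between any two uniformly convex domains with smooth boundary, and their map is smooth up to the boundary. (A bounded convex domain is uniformly convex if its boundary has positive principal curvatures, and strictly convex if its boundary contains no segment.) Our main result removes both the smoothness and the uniform convexity:

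\begin{theorem}
\label{main}
Between any two bounded convex domains $\Omega,\tO \subset \R^n$, there is exactly one minimal Lagrangian diffeomorphism $f$ which is the gradient of a convex function. This map is real analytic. If both domains are strictly convex, it extends to a homeomorphism of their closures.
\end{theorem}

Regularity up to the boundary requires less than is assumed in \cite{BW}:

\begin{theorem}
\label{regularity}
Let $\Omega$ and $\tO$ be bounded convex domains with smooth boundary. Assume that $n = 2$, or that at least one of the two domains is uniformly convex. Then $f$ extends to a smooth diffeomorphism of the closures.
\end{theorem}

The additional hypotheses in these boundary statements cannot be omitted:

\begin{theorem}
\label{examples}
{\rm (i)} For each $n \geq 3$, there are bounded strictly convex domains $\Omega,\tO \subset \R^n$ with $C^\infty$ boundary such that $f$ is not H\"older continuous on $\cO$ for any exponent. Each boundary has positive principal curvatures except at two points.

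{\rm (ii)} For each $n \geq 4$, there are bounded convex domains $\Omega,\tO \subset \R^n$ such that $f$ has no continuous extension to $\cO$.
\end{theorem}

We leave open whether continuity can fail for $n \leq 3$, or for smooth domains.

The theorem of Brendle and Warren was reproved by Huang \cite{Huang} using a parabolic flow. Wang, Huang, and Bao \cite{WHB} extended it to related equations and to graphs with small prescribed mean curvature. These papers assume that both domains are smooth and uniformly convex, as do all other extensions that we know of.

By the work of Harvey and Lawson \cite{HL}, the graph of $\nabla u$ is minimal precisely when $F(D^2 u)$ is constant, where $F(M) = \sum_i \arctan \lambda_i$ and the $\lambda_i$ are the eigenvalues of $M$. Theorem \ref{main} therefore concerns the following problem: \\

$(\star)$ \textit{Determine $c \in \R$ and a smooth convex function $u$ on $\Omega$ with $F(D^2 u) = c$ whose gradient maps $\Omega$ diffeomorphically onto $\tO$.} \\

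The corresponding problem for the Monge-Amp\`ere equation is well understood. Delano\"e \cite{Delanoe}, Caffarelli \cite{Caffarelli2}, and Urbas \cite{Urbas} treated uniformly convex domains. For arbitrary bounded convex domains, Caffarelli \cite{Caffarelli1} showed that the gradient is H\"older continuous up to the boundary, and Collins and Tong \cite{CT} obtained every exponent less than $1$. Chen, Liu, and Wang \cite{CLW} proved global $C^{2,\alpha}$ regularity for convex $C^{1,1}$ domains. Theorem \ref{examples} shows that the analogues of these last three results are false for $(\star)$ in higher dimensions.

In Section 2, we show that solutions on approximating domains cannot collapse into $\partial(\Omega \times \tO)$. The proof applies a Hopf barrier to the function $\langle x,\nabla u \rangle$, which is used for a different purpose in \cite{CT}. Existence and uniqueness are deduced in Sections 3 and 4. In Section 5, we prove Theorem \ref{regularity} by adapting the estimates of \cite{BW} and \cite{Urbas}. Section 6 contains a comparison principle, which is applied in Sections 7 and 8 to prove Theorem \ref{examples}. At several points we use $x+y$ as a coordinate on $\Sigma$. This idea goes back to Minty \cite{Minty}; for the present equation, see \cite{Yuan} and \cite{CSY}.

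\section{Approximate solutions of $(\star)$}

Let $u$ be a smooth convex function with $F(D^2 u)$ constant, and write $M = D^2 u$. The linearized operator $L\varphi = \tr[(I+M^2)^{-1} D^2 \varphi]$ is the Laplace operator of the graph of $\nabla u$. Since $F$ is concave on nonnegative matrices, we have
\begin{equation}
\label{derivatives}
L(\partial_w u) = 0, \qquad L(\partial_w \partial_w u) \geq 0
\end{equation}
for every $w \in \R^n$. If $\Phi$ is a function of $(x,y)$ and $M$ is diagonal at a given point, then at that point
\begin{equation}
\label{trace}
L[\Phi(x,\nabla u)] = \sum_{i=1}^n \frac{\Phi_{x_i x_i} + 2\lambda_i \, \Phi_{x_i y_i} + \lambda_i^2 \, \Phi_{y_i y_i}}{1+\lambda_i^2}
\end{equation}
(see \cite{BW}, Section 2). If $(u,c)$ solves $(\star)$ and $v$ is the Legendre transform of $u$, then $(v,\frac{n\pi}{2}-c)$ solves $(\star)$ with the two domains interchanged. Both functions are Lipschitz, and so extend to the closures.

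Let $\Omega$ and $\tO$ be bounded convex domains. Choose smooth uniformly convex domains $\Omega_k$ and $\tO_k$ which converge to them in the Hausdorff sense. After translating, all these domains contain $B_r(0)$ and lie in $B_R(0)$. By \cite{BW}, the problem $(\star)$ for $\Omega_k,\tO_k$ has a solution $(u_k,c_k)$ with $u_k \in C^\infty(\cO_k)$ and $D^2 u_k > 0$ on $\cO_k$. Let $L_k$ be its linearized operator.

For $x \in \partial \Omega_k$, let $\nu$ and $\tilde{\nu}$ be the outer unit normals at $x$ and $\nabla u_k(x)$. The function $\langle \nabla u_k,\tilde{\nu} \rangle$ is maximal at $x$. Hence
\begin{equation}
\label{oblique}
D^2 u_k(x) \, \tilde{\nu} = \mu \, \nu, \qquad \mu > 0, \qquad \langle \nu,\tilde{\nu} \rangle > 0.
\end{equation}
Along a subsequence, the graphs of $\nabla u_k$ over $\cO_k$ converge in the Hausdorff sense to a compact set $\Gamma \subset \cO \times \ctO$. This set projects onto $\cO$. It is monotone: $\langle x-x',y-y' \rangle \geq 0$ for any two of its points.

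\begin{proposition}
\label{key}
Let $G_k \in C^2(\cO_k)$ and $G \in C(\cO)$ satisfy $G_k(x_k) \to G(x)$ whenever $x_k \to x$. Assume that $L_k G_k \leq o(1)$ uniformly in $\Omega_k$, and that $\partial_{\tilde{\nu}} G_k \geq 0$ on $\partial \Omega_k$. Then there is a point $(x^*,y^*) \in \Gamma \cap (\Omega \times \tO)$ with $G(x^*) = \min G$.
\end{proposition}

\textbf{Proof.}
We may assume that $\min G = 0$. Let $p^* = (x^*,y^*)$ minimize $W(x,y) = \langle x,y \rangle$ on the compact set $A = \{(x,y) \in \Gamma: G(x) = 0\}$, and put $W^* = W(p^*)$. Suppose that $p^* \notin \Omega \times \tO$.

Let $0 < t \leq 1$. If $y^* \in \partial \tO$, we take an outer unit normal $e$ of $\tO$ at $y^*$ and set $(x_t,y_t) = (x^*+te,y^*)$. Otherwise, we take an outer unit normal $e$ of $\Omega$ at $x^*$ and set $(x_t,y_t) = (x^*,y^*+te)$. In both cases,
\[W(x_t,y_t) \geq W^* + rt, \qquad \langle x-x_t,y-y_t \rangle \geq 0 \quad \text{for all } (x,y) \in \Gamma.\]
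Write $z = x+y$ and $z_t = x_t+y_t$. The second inequality gives $|(x,y) - (x_t,y_t)| \leq |z-z_t|$ on $\Gamma$. Hence, for some $\kappa \in (0,1)$ depending only on $r$ and $R$,
\begin{equation}
\label{inner.ball}
W \geq W^* + \frac{rt}{2} \quad \text{on } \Gamma \cap \{|z-z_t| \leq \kappa t\}.
\end{equation}

On the annulus $\mathcal{A} = \{\kappa t \leq |z-z_t| \leq 2t\}$, we consider the function
\[\zeta(z) = \delta t \, \big ( t^{2n} \, |z-z_t|^{-2n} - 2^{-2n} \big ).\]
Choose $\delta > 0$, independent of $t$, such that $\zeta \leq \frac{rt}{2}$ and $|\nabla \zeta| \leq \frac{r}{2}$ on $\mathcal{A}$. By (\ref{trace}), we have $L_k[\zeta(x+\nabla u_k)] = \tr(a \, D^2 \zeta)$, where $a$ has eigenvalues $(1+\lambda_i)^2/(1+\lambda_i^2) \in [1,2]$. This expression is at least $2^{-2n} n\delta/t$. We fix $t$ so small that it is at least $n+2$.

Given $\Lambda > 0$, define
\[\Phi_k(x) = \Lambda \, G_k(x) + \langle x,\nabla u_k(x) \rangle - \zeta(x+\nabla u_k(x))\]
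on the set of all $x \in \cO_k$ with $x + \nabla u_k(x) \in \mathcal{A}$. Since $L_k \langle x,\nabla u_k \rangle \leq n$ by (\ref{trace}), we have $L_k \Phi_k < 0$ for large $k$. At points of $\partial \Omega_k$, (\ref{oblique}) gives
\[\partial_{\tilde{\nu}} \Phi_k \geq \langle \tilde{\nu},\nabla u_k \rangle + \mu \, \langle x,\nu \rangle - \langle \nabla \zeta,\tilde{\nu} + \mu \nu \rangle \geq \frac{r}{2} \, (1+\mu) > 0.\]
Therefore, $\Phi_k$ attains its minimum where $x + \nabla u_k(x) \in \partial \mathcal{A}$.

The point $z^* = x^*+y^*$ has distance $t$ from $z_t$. Thus it lies in the interior of $\mathcal{A}$, and $\zeta(z^*) > 0$. Letting $k \to \infty$, we find $(x,y) \in \Gamma$ with $z \in \partial \mathcal{A}$ and
\[\Lambda \, G(x) + W(x,y) - \zeta(z) \leq W^* - \zeta(z^*).\]
By (\ref{inner.ball}), $z$ is not on the inner sphere, so $\zeta(z) = 0$. Letting $\Lambda \to \infty$, we obtain a point of $A$ at which $W \leq W^* - \zeta(z^*)$. This contradicts the choice of $p^*$. \\

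\section{Existence of a solution to $(\star)$}

We normalize $u_k(0) = 0$ and denote the Legendre transform of $u_k$ by $v_k$. These functions are uniformly Lipschitz. By a theorem of Chen, Warren, and Yuan \cite{CWY}, the Hessian of a smooth convex solution of $F(D^2 u) = c$ at the center of a ball is bounded in terms of $n$, the radius, and the oscillation of $u$ on the ball. We combine this with the Evans-Krylov and Schauder estimates \cite{GT}. Along a subsequence, $c_k \to c$, and $u_k \to u$ and $v_k \to v$ smoothly on compact subsets of $\Omega$ and $\tO$, respectively. The limits solve analytic elliptic equations, so they are real analytic \cite{Morrey}.

\begin{proposition}
The pair $(u,c)$ solves $(\star)$.
\end{proposition}

\textbf{Proof.}
Proposition \ref{key} with $G_k = 0$ yields $x^* \in \Omega$ and $y^* \in \tO$ with $\nabla u(x^*) = y^*$ and $\nabla v(y^*) = x^*$. We know that $\nabla u(\Omega) \subset \ctO$. Suppose that $\nabla u(x) \in \partial \tO$ for some $x \in \Omega$, and let $e$ be an outer normal at this point. Then $\partial_e u$ has an interior maximum, so it is constant by (\ref{derivatives}). This is incompatible with $\nabla u(x^*) \in \tO$. Hence $\nabla u(\Omega) \subset \tO$, and likewise $\nabla v(\tO) \subset \Omega$. We can now pass to the limit in the identities $\nabla v_k \circ \nabla u_k = \text{id}$ and $\nabla u_k \circ \nabla v_k = \text{id}$, and the assertion follows. \\

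\begin{proposition}
\label{continuity}
If $\tO$ is strictly convex, then $u$ has exactly one subgradient in $\ctO$ at each point of $\cO$, and $f = \nabla u$ extends continuously to $\cO$.
\end{proposition}

\textbf{Proof.}
Every limit of $\nabla u$ at a point $x \in \partial \Omega$ is a subgradient at $x$. If there were two subgradients in $\ctO$, their midpoint $y$ would be a subgradient lying in $\tO$. This would give $x = \nabla v(y) \in \Omega$, a contradiction. \\

If both domains are strictly convex, this applies to $f$ and $f^{-1}$, so $f$ extends to a homeomorphism.

\section{Uniqueness}

Let $(u,c)$ be the solution found above, and let $(\hat{u},\hat{c})$ be any solution of $(\star)$. By passing to Legendre transforms, we may arrange that $\hat{c} \geq c$. Choose $t_k \to 1$ such that $t_k \cO_k \subset \Omega$ and $t_k \tO \subset \tO_k$, and put $\hat{u}_k(x) = \hat{u}(t_k x)$. Then
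\[\nabla \hat{u}_k(\cO_k) \subset \tO_k, \qquad F(D^2 \hat{u}_k) \geq \hat{c} - n \, |\log t_k|.\]
The inclusion shows that $G_k = u_k - \hat{u}_k$ satisfies $\partial_{\tilde{\nu}} G_k \geq 0$ on $\partial \Omega_k$. The concavity of $F$ gives
\[L_k G_k \leq c_k - F(D^2 \hat{u}_k) \leq o(1).\]
By Proposition \ref{key}, $u - \hat{u}$ attains its minimum at a point of $\Omega$. Since $L(u-\hat{u}) \leq c - \hat{c} \leq 0$, the strong maximum principle implies that $u - \hat{u}$ is constant. Theorem \ref{main} is proved.

\section{Regularity at the boundary}

In this section, both boundaries are smooth. After interchanging the domains if necessary, Theorem \ref{regularity} reduces to three cases:
\begin{itemize}
\item[(A)] $\tO$ is uniformly convex;
\item[(B)] $n = 2$ and $c < \frac{\pi}{2}$;
\item[(C)] $n = 2$ and $c = \frac{\pi}{2}$.
\end{itemize}
In case (C), the equation reads $\det D^2 u = 1$. Theorem 1.1 in \cite{CLW} states that a convex solution of this equation whose gradient maps one bounded convex $C^{1,1}$ domain onto another lies in $C^{2,\alpha}(\cO)$. The boundary condition is then oblique as in (\ref{oblique}), and Schauder theory settles this case.

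In the other cases, choose a smooth convex function $h$ on $\R^n$ with $\Omega = \{h < 0\}$, for instance a suitable function of the Minkowski functional. Let $h_k = h + |x|^2/k$ and $\Omega_k = \{h_k < 0\}$. In case (B), we define $\tilde{h}_k$ and $\tO_k$ in the same way. In case (A), we take $\tO_k = \tO$ and $\tilde{h}_k = \tilde{h}$, where $\tilde{h}$ is a defining function with $D^2 \tilde{h} \geq \theta I$ and $\theta > 0$ (see \cite{BW}, Appendix A). By Sections 3 and 4, we may assume that $u_k$ converges to the solution of $(\star)$.

We now estimate $u_k$ for large $k$. The index is suppressed, and all constants are independent of it. Put
\[H = \tilde{h}(\nabla u), \qquad \beta = \nabla \tilde{h}(\nabla u), \qquad \chi = \langle \nabla h,\beta \rangle.\]
On $\partial \Omega$, we have $\chi > 0$ and $\nabla H = M\beta = \mu \, \nabla h$ for a positive function $\mu$. In particular, $\partial_\beta H = \mu \chi$. Differentiating $H = 0$ twice along the boundary gives
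\begin{equation}
\label{twice}
\partial_\beta \partial_w \partial_w u + D^2 \tilde{h}(Mw,Mw) = \mu \, D^2 h(w,w)
\end{equation}
for each tangent vector $w$.

\begin{lemma}
\label{obliqueness}
In case {\rm (A)}, we have $h \geq CH$ and $\chi \geq \frac{1}{C} + CH$ in $\Omega$. In particular, $\mu \geq \frac{1}{C}$ and $\chi \geq \frac{1}{C}$ on $\partial \Omega$.
\end{lemma}

\textbf{Proof.}
The largest eigenvalue of $M$ is at least $\tan \frac{c}{n}$. Hence (\ref{trace}) gives
\begin{equation}
\label{LH}
LH \geq \theta \, \sin^2 \frac{c}{n} \geq \frac{1}{C}.
\end{equation}
It also shows that $Lh$ and $L\chi$ are bounded. So $h - CH$ and $\chi - CH$ are supersolutions for large $C$, and the first assertion follows. The function $\chi - CH$ attains its minimum at a boundary point. At that point,
\[C \mu \chi \geq \partial_\beta \chi = D^2 h(\beta,\beta) + \mu \, D^2 \tilde{h}(\nabla h,\nabla h) \geq \theta \mu \, |\nabla h|^2.\]
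Dividing by $\mu$ gives the second assertion. \\

\begin{lemma}
\label{mu}
In case {\rm (A)}, we have $\mu \leq C$ on $\partial \Omega$.
\end{lemma}

\textbf{Proof.}
Let $p = -h$ and $q = -H$, and write $|\xi|_g^2 = \langle (I+M^2)^{-1} \xi,\xi \rangle$. Then $Lp \leq 0$, $Lq \geq -C$, and $0 \leq p \leq Cq$. Moreover,
\begin{align*}
\chi &= \langle (I+M^2)^{-1} \nabla h,\beta \rangle + \langle (I+M^2)^{-1} M \nabla h,M\beta \rangle \\
&\leq |\beta| \, |\nabla p|_g + |\nabla h| \, |\nabla q|_g.
\end{align*}
By Lemma \ref{obliqueness}, it follows that $|\nabla p|_g^2 + |\nabla q|_g^2 \geq \frac{1}{C}$ wherever $q$ is small. Choose $K$ large, and then $\delta > 0$ so small that this bound holds and $2Kp,2Kq \leq 1$ on $\{q \leq \delta\}$. For every $A \geq 1$, the function $\Phi = q + Kq^2 - A \, (p - Kp^2)$ satisfies
\[L\Phi \geq -2C + 2K \, (|\nabla p|_g^2 + |\nabla q|_g^2) \geq 0 \quad \text{on } \{q \leq \delta\}.\]
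The maps $\nabla v_k$ converge uniformly on the compact set $\{\tilde{h} = -\delta\}$, and their limit takes values in the open limit domain. Therefore, $p$ has a uniform positive lower bound on $\{q = \delta\}$. We can thus fix $A$ so that $\Phi \leq 0$ there. As $\Phi = 0$ on $\partial \Omega$, we conclude that $\Phi \leq 0$ on $\{q \leq \delta\}$. This implies $\mu \leq A$. \\

\begin{proposition}
\label{c2}
In cases {\rm (A)} and {\rm (B)}, we have $M \leq CI$ in $\Omega$. Moreover, $\mu \geq \frac{1}{C}$ and $\chi \geq \frac{1}{C}$ on $\partial \Omega$.
\end{proposition}

\textbf{Proof.}
In case (B), we have $M \leq (\tan c) \, I$, so $L$ is uniformly elliptic. The function $H$ is a subsolution, and it is uniformly negative on compact subsets of the limit domain. The Hopf lemma gives $\mu \geq \frac{1}{C}$. The bound for $\chi$ follows from $\mu \chi = \langle M\beta,\beta \rangle \geq \frac{1}{C} \, |M\beta|^2 = \frac{1}{C} \, \mu^2 \, |\nabla h|^2$.

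In case (A), we follow \cite{BW}, with $H$ replacing $h$ as the barrier. Let $m$ be the maximum of $\langle Mw,w \rangle$ over all unit vectors $w$ tangent to $\partial \Omega$. Fix a point $x_0$ and a vector $w$ where it is attained. At any boundary point and for any $e \in \R^n$, the vector $e' = e - \chi^{-1} \langle \nabla h,e \rangle \, \beta$ is tangential, so $\langle M\beta,e' \rangle = 0$. By Lemmas \ref{obliqueness} and \ref{mu},
\begin{equation}
\label{split}
\langle Me,e \rangle \leq m \, |e'|^2 + C \, \langle \nabla h,e \rangle^2.
\end{equation}
Take $e = w$, so that equality holds at $x_0$. Since $\chi \geq \frac{1}{C}$ on $\partial \Omega$, the right hand side agrees there with $\Phi(x,\nabla u)$ for some function $\Phi$ whose $C^2$ norm is at most $C(m+1)$. By (\ref{derivatives}), (\ref{trace}), and (\ref{LH}), the function
\[\partial_w \partial_w u - \Phi(x,\nabla u) + C' (m+1) \, H\]
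is a subsolution for large $C'$. It is nonpositive on $\partial \Omega$ and vanishes at $x_0$, so its derivative in the direction $\beta$ is nonnegative at $x_0$. As $|M\beta| \leq C$, we obtain $\partial_\beta \partial_w \partial_w u(x_0) \geq -C(m+1)$. Now (\ref{twice}) yields $\theta m^2 \leq C(m+1)$, whence $m \leq C$. By (\ref{split}), $M$ is bounded on $\partial \Omega$. By (\ref{derivatives}), it is bounded in $\Omega$. \\

At the end of Section 2 of \cite{BW}, the problem is rewritten as a concave uniformly elliptic equation with a uniformly oblique boundary condition. That reduction applies here in view of Proposition \ref{c2}. The only change is that we have no positive lower bound for $M$, so we keep $\arctan s$ on all of $[0,C]$ and continue it by $s$ for $s \leq 0$. The resulting operator is still concave and of class $C^2$. Theorem 1.1 of Lieberman and Trudinger \cite{LT} gives uniform global $C^{2,\gamma}$ bounds, and Schauder theory gives bounds of all orders.

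From now on, $u$ again denotes the solution for the limit domains. It lies in $C^\infty(\cO)$ and satisfies (\ref{twice}) and the bounds of Proposition \ref{c2}. The next result completes the proof of Theorem \ref{regularity}.

\begin{proposition}
The matrix $M = D^2 u$ is positive definite on $\cO$.
\end{proposition}

\textbf{Proof.}
We already know this in $\Omega$. Suppose that $Mw = 0$ at a point $x_0 \in \partial \Omega$, where $|w| = 1$. Then $\mu \, \langle \nabla h,w \rangle = \langle M\beta,w \rangle = 0$, so $w$ is tangential. By (\ref{twice}), $\partial_\beta \partial_w \partial_w u(x_0) \geq 0$. Hence $\langle Mw,w \rangle \leq O(s^2)$ at the points $x_0 - s\beta$, $s > 0$.

Fix $a$ with $M < aI$ on $\cO$. The similarity $(x,y) \mapsto (x+ay,ax-y)$ takes $\Sigma$ to a gradient graph with Hessian $N = (aI-M)(I+aM)^{-1} > 0$, and $F(N) = n \arctan a - c$. By (\ref{derivatives}), $\langle Nw,w \rangle$ is subharmonic on $\Sigma$. Therefore, the function
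\[\frac{a - \langle Nw,w \rangle}{1+a^2} = \langle M(I+aM)^{-1} w,w \rangle\]
is a positive supersolution of $L$ in $\Omega$. It is bounded above by $\langle Mw,w \rangle$, which contradicts the Hopf lemma at $x_0$. \\

\section{A comparison principle for symmetric pairs}

We write $x = (x_1,x_2,x'')$ with $x'' \in \R^{n-2}$, and put $Px = (x_2,x_1,x'')$. In the rest of the paper, $\tO = P\Omega$. If $(u,c)$ solves $(\star)$, then so does $(v \circ P,\frac{n\pi}{2}-c)$. By uniqueness, $c = \frac{n\pi}{4}$, and we can normalize $u$ so that $u = v \circ P$. Thus $Pf$ is an involution of $\Omega$, and
\begin{equation}
\label{fenchel}
u(x) \geq \tfrac{1}{2} \, \langle x,Px \rangle \quad \text{on } \cO.
\end{equation}
Equality holds if and only if $Px$ is a subgradient of $u$ at $x$. In that case, we call $x$ a \emph{fixed point}.

If $y \in \ctO$ is a subgradient at $x$, then $Px$ is a subgradient at $Py$. By monotonicity, the vector $d = x - Py$ satisfies
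\begin{equation}
\label{cone}
2 d_1 d_2 + |d''|^2 \leq 0.
\end{equation}

\begin{lemma}
\label{fixed}
Suppose that a line parallel to $e_1 - e_2$ meets $\Omega$. Assume that at both of its intersections with $\partial \Omega$ there is an outer normal $\nu$ with $\nu'' = 0$, such that $\nu_1 \nu_2 < 0$ or $\nu = -e_1$. Then the line contains a fixed point.
\end{lemma}

\textbf{Proof.}
Let $p$ minimize $u(x) - \frac{1}{2} \langle x,Px \rangle$ on the closed segment in which the line meets $\cO$. Let $y$ be a limit of $\nabla u$ at $p$ along the segment, and put $d = p - Py$. The derivative of our function at $p$ in the direction $e_1-e_2$ is $d_1-d_2$. If $p \in \Omega$, then $d_1 = d_2$, and (\ref{cone}) gives $d = 0$.

At the endpoint in the direction $e_1-e_2$, we have $\nu_1 > 0 > \nu_2$ and $d_1 \leq d_2$, so $d_1 \leq 0 \leq d_2$ by (\ref{cone}). At the other endpoint, $\nu_1 < 0 \leq \nu_2$ and $d_1 \geq 0 \geq d_2$. In either case, $\langle \nu,d \rangle \geq 0$ because $Py \in \cO$. Hence $\nu_1 d_1 = \nu_2 d_2 = 0$. It follows that $d_1 = 0$ and $d'' = 0$. If $\nu_2 \neq 0$, then $d = 0$. If $\nu = -e_1$, then $Pp = y + |d_2| \, \nu$ is again a subgradient at $p$. \\

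For $z \in \R^n$, we define
\[\psi(z) = \max_{y \in \ctO} \big ( \langle z,y \rangle - v(y) - \tfrac{1}{2} |y|^2 \big ), \qquad \varphi(z) = \psi(z) - \tfrac{1}{2} z_1^2 - \tfrac{1}{4} |z''|^2.\]
The function $\psi$ is of class $C^1$, and $y = \nabla \psi(z) \in \ctO$ is the unique maximizer. If $x = z-y$ lies in $\Omega$, then $y = \nabla u(x)$. In that case, $\psi$ is smooth near $z$ and $D^2 \psi = M(I+M)^{-1}$. Putting $Q = \operatorname{diag}(1,-1,0,\ldots,0)$, we obtain
\begin{equation}
\label{rotated}
F(Q + 2D^2 \varphi) = F\big((M-I)(M+I)^{-1}\big) = c - \frac{n\pi}{4} = 0.
\end{equation}

Let $b$ be a smooth function with $b \circ P = -b$. Given $z$, we write $q = z_2-z_1$ and
\begin{align*}
X &= -\partial_1 b, & s &= z_2 - Y, & x'' &= \tfrac{1}{2} z'' - \nabla'' b, \\
Y &= \partial_2 b, & t &= z_1 - X, & y'' &= \tfrac{1}{2} z'' + \nabla'' b.
\end{align*}
We call $b$ \emph{admissible} at $z$ if the condition $(Y,t,y'') \in \cO$ implies both $(X,s,x'') \in \Omega$ and $F(Q+2D^2 b(z)) < 0$.

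\begin{lemma}
\label{comparison}
{\rm (i)} If $b$ is admissible at $z$, then $\varphi - b$ has no local maximum at $z$.

{\rm (ii)} We have $\varphi \leq 0 = b$ on $\{z_1 = z_2\}$.

{\rm (iii)} Let $p$ be a fixed point and $z = p + Pp$. If $\varphi \leq b$ at $z + \iota e_2$ for all small $\iota > 0$, then $p_1 \leq \partial_2 b(z)$.
\end{lemma}

\textbf{Proof.}
At a local maximum, $\nabla \psi(z) = (t,Y,y'')$ lies in $\ctO$. By admissibility, $z - \nabla \psi(z) = (X,s,x'')$ lies in $\Omega$. Hence $\varphi$ is smooth near $z$ and $D^2 \varphi(z) \leq D^2 b(z)$, which contradicts (\ref{rotated}). This proves (i).

If $Pz = z$, then (\ref{fenchel}) gives
\[\langle z,y \rangle - v(y) - \tfrac{1}{2} |y|^2 \leq \tfrac{1}{2} \langle z,y+Py \rangle - \tfrac{1}{4} |y+Py|^2 \leq \tfrac{1}{4} |z|^2,\]
which is (ii). In the situation of (iii), equality holds for $y = Pp$. Thus $\varphi(z) = b(z)$ and $\partial_2 \varphi(z) = p_1$, and (iii) follows. \\

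To check admissibility, we use the expansion
\begin{equation}
\label{expansion}
\begin{gathered}
F(Q+2D^2 b) = \mathcal{L}b + E, \qquad \mathcal{L} = \partial_1^2 + \partial_2^2 + 2\Delta'', \\
|E(z)| \leq C \, |q| \, \max_{[z,Pz]} |D^2 b| \, |D^3 b|.
\end{gathered}
\end{equation}
Indeed, $\mathcal{L}b$ is the linear term in the Taylor expansion of $F$ at $Q$, so $|\nabla E| \leq C \, |D^2 b| \, |D^3 b|$. Moreover, $E$ is odd under $P$ because $PQP = -Q$, so $E$ vanishes on $\{q = 0\}$.

\section{Failure of H\"older continuity}

In this section, we prove Theorem \ref{examples}(i). Let $n \geq 3$, $m = 500$, and $\kappa = \frac{1}{3m}$. Put $g(\sigma) = \exp(-\sigma^{-\kappa})$ for $\sigma > 0$ and $g(\sigma) = 0$ for $\sigma \leq 0$. Let $\gamma$ be a smooth convex function on $\R$ with $\gamma(\tau) = 0$ for $\tau \leq 0$ and $\gamma(\tau) = g(\sqrt{\tau})$ for small $\tau > 0$. For $(s,w) \in \R \times \R^{n-2}$, we define
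\[N = (s^m + |w|^m)^{1/m}, \quad \tau = N-s, \quad \rho_0 = \gamma(\tau), \quad \rho_1 = \gamma\big((s^2+|w|^2)^2\big),\]
and $\rho = \rho_0+\rho_1$. The function $\rho$ is convex. It is smooth, since $\gamma$ vanishes to infinite order at $0$. Its Hessian is positive definite away from the origin.

Let $\sigma_0 > 0$ be small, let $\varepsilon = \frac{1}{2} \, g'(\sigma_0)$, and define
\[\Omega = \{x \in \R^n: \rho(x_2,x'') + x_1^2/\varepsilon < x_1\}.\]
This domain is smooth, bounded, and strictly convex. Its boundary has positive principal curvatures except at $0$ and $\varepsilon e_1$. Below, $C$ is independent of $\sigma_0$, and the symbol $o(\cdot)$ refers to the limit $\sigma_0 \to 0$.

Choose a smooth radial function $K: \R^{n-2} \to [1,2]$ such that $K-1$ has compact support and $\Delta K(0) < 0$. Let $B(\sigma,w) = g(\sigma) \, K(\sigma^{-1-2\kappa} w)$, extended by zero for $\sigma \leq 0$. For $0 < \sigma \leq \sigma_0$ and $j = 1,2,3$, we have
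\begin{equation}
\label{B}
\begin{gathered}
g^{(j)}/g^{(j-1)} = (\kappa+o(1)) \, \sigma^{-1-\kappa}, \qquad \partial_\sigma^j B = (K+o(1)) \, g^{(j)}, \\
\Delta_w \partial_\sigma B = (\Delta K + o(1)) \, \sigma^{-2-4\kappa} \, g',
\end{gathered}
\end{equation}
where $K$ and $\Delta K$ are evaluated at $\sigma^{-1-2\kappa} w$. All derivatives of $B$ up to order three are $O(\sigma^{-C} g(\sigma))$. Our barrier is
\[b(z) = B(S,z'') - B(T,z''), \qquad S = z_2 - \tfrac{1}{2} z_1, \quad T = z_1 - \tfrac{1}{2} z_2.\]

In the next three lemmas, we fix $z$ with $q > 0$, $0 < S < \sigma_0$, and $(Y,t,y'') \in \cO$. Note that $S - T = \frac{3}{2} q$ and
\[X = \tfrac{1}{2} \, \partial_\sigma B(S,z'') + \partial_\sigma B(T,z''), \qquad Y = \partial_\sigma B(S,z'') + \tfrac{1}{2} \, \partial_\sigma B(T,z'').\]
Put $\delta = 1 - g'(T)/g'(S) \in (0,1]$. By (\ref{B}), we have $\frac{1}{4} g'(S) \leq X \leq Y \leq 5g'(S)$ and $\frac{1}{4} \delta g'(S) \leq Y-X \leq \frac{3}{2} \delta g'(S)$. Consequently,
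\begin{equation}
\label{ratio}
e^{-6\delta} \leq X/Y \leq 1 - \delta/20.
\end{equation}

\begin{lemma}
\label{location}
We have $\tau(t,y'') \leq 2S^2$, $|z''| \leq CS^{1+3\kappa}$, and $s,t,q \leq 2S$. Moreover,
\[q \leq \delta \leq 2\kappa q S^{-1-\kappa}, \qquad s-t = (1+o(1)) \, q, \qquad x'' = (1+o(q)) \, y''.\]
\end{lemma}

\textbf{Proof.}
Since $\gamma(\tau(t,y'')) \leq Y \leq 5g'(S) < \gamma(2S^2)$, we have $\tau(t,y'') \leq 2S^2$. In particular, $z_1 \geq t \geq -2S^2$. Also, $z_1 < z_2$ implies $z_1 < z_2 < 2S$. This gives the bounds for $s$, $t$, and $q = S - \frac{1}{2} z_1$.

Since $1 \leq g''/g' \leq \kappa \sigma^{-1-\kappa}$ and $g''$ is increasing on $(0,\sigma_0]$, we obtain the two bounds for $\delta$. Hence $Y-X = o(q)$, and $s-t = q - (Y-X) = (1+o(1)) \, q$. As $K$ is radial, we have $\nabla'' b = \lambda z''$ with $|\lambda| \leq CqS^{-C} g(S) = o(q)$. This gives the relation between $x''$ and $y''$. Finally, we have the general inequality
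\begin{equation}
\label{N}
|w|^m = N^m - s^m \leq m N^{m-1} \tau.
\end{equation}
At $(t,y'')$, where $N = \tau + t \leq 3S$, it yields $|y''| \leq CS^{1+1/m}$. \\

\begin{lemma}
\label{inside}
The point $(X,s,x'')$ lies in $\Omega$.
\end{lemma}

\textbf{Proof.}
The function $\tau$ is nonincreasing in its first variable. So on the segment from $(t,y'')$ to $(s,y'')$, we have $\tau \leq 2S^2$ and $N \leq 3S$. On this segment,
\[-\partial_s \tau = 1 - \Big ( 1 - \frac{\tau}{N} \Big )^{m-1} \geq \frac{1}{2} \, \min \Big \{ 1,\frac{(m-1) \, \tau}{N} \Big \} \geq \frac{m-1}{6S} \, \tau.\]
By (\ref{N}), we also have $0 \leq \langle w,\nabla_w \tau \rangle \leq m\tau$. Using Lemma \ref{location}, we conclude that
\[\tau(s,x'') \leq e^{-mq/(8S)} \, \tau(t,y'').\]
Since $\rho_0 = \exp(-\tau^{-\kappa/2})$ and $\tau(t,y'') \leq 2S^2$, this implies
\[\rho_0(s,x'') \leq \exp \Big ( -\frac{m}{32} \, \kappa q S^{-1-\kappa} \Big ) \, \rho_0(t,y'') \leq e^{-7\delta} \, \rho_0(t,y'').\]
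Together with (\ref{ratio}), we obtain
\[\frac{\rho_0(s,x'')}{X} + \frac{X}{\varepsilon} \leq \Big ( 1 - \frac{\delta}{20} \Big ) \Big ( \frac{\rho_0(t,y'')}{Y} + \frac{Y}{\varepsilon} \Big ) \leq \Big ( 1 - \frac{\delta}{20} \Big ) \, (1-\vartheta),\]
where $\vartheta = \rho_1(t,y'')/Y$. The last step uses $(Y,t,y'') \in \cO$.

The points $(t,y'')$ and $(s,x'')$ have distance at most $2\delta$ and lie in a ball of radius $CS$ about the origin. On this ball, $\rho_1 + |\nabla \rho_1| \leq g(S)^2$. Hence $\vartheta = o(1)$ and $\rho_1(s,x'')/X \leq \vartheta + o(\delta)$. Adding the two estimates gives
\[\frac{\rho(s,x'')}{X} + \frac{X}{\varepsilon} \leq 1 - \frac{\delta}{20} + o(\delta) < 1,\]
as required. \\

\begin{lemma}
\label{supersolution}
We have $F(Q+2D^2 b(z)) < 0$.
\end{lemma}

\textbf{Proof.}
We compute
\[\mathcal{L}b(z) = \int_T^S \big ( \tfrac{5}{4} \, \partial_\sigma^3 B + 2 \Delta_w \partial_\sigma B \big )(\sigma,z'') \, d\sigma.\]
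By (\ref{B}), the integrand equals $(2\Delta K + o(1)) \, \sigma^{-2-4\kappa} g'(\sigma)$ for $\sigma > 0$. For $\frac{S}{2} \leq \sigma \leq S$, the argument of $K$ is $O(S^\kappa)$ by Lemma \ref{location}, so the integrand is at most $-g'(\sigma)$. For $\sigma \leq \frac{S}{2}$, it is $O(S^{-C} g(\frac{S}{2})) = o(g(S))$. In both of the cases $T \geq \frac{S}{2}$ and $T < \frac{S}{2}$, it follows that $\mathcal{L}b(z) \leq -q \, g(S)$. The error term in (\ref{expansion}) is at most $CqS^{-C} g(S)^2$, and the assertion follows. \\

\begin{proposition}
\label{first.barrier}
If $\sigma_0$ is small enough, then $\varphi \leq b$ on $U = \{z_1 \leq z_2, \, S \leq \sigma_0\}$.
\end{proposition}

\textbf{Proof.}
On $U$, we have $b \geq 0$ and $|z_2| \leq |z_1| + \sigma_0$. Since $\psi$ is Lipschitz, $\varphi - b$ attains its maximum over $U$ at some point $z$. Suppose that the maximum is positive. Then $q > 0$ by Lemma \ref{comparison}(ii). If $S = \sigma_0$, then $\partial_2 \psi(z) \geq Y > \varepsilon$, which is impossible because $\nabla \psi(z) \in \ctO$. So $z$ is an interior point of $U$.

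If $S > 0$, then $b$ is admissible at $z$ by Lemmas \ref{inside} and \ref{supersolution}. If $S \leq 0$, then $(Y,t,y'') = (0,z_1,\frac{1}{2} z'')$. This point can lie in $\cO$ only if $z_1 = 0$, which would force $S = q > 0$. So $b$ is admissible in this case too. This contradicts Lemma \ref{comparison}(i). \\

We now fix $\sigma_0$. For $0 < \sigma < \frac{\varepsilon}{2}$, consider the line $\{x_1+x_2 = \sigma, \, x'' = 0\}$, which passes through $\sigma e_1 \in \Omega$. At a boundary point on this line, the vector $(2x_1/\varepsilon - 1,\partial_s \rho(x_2,0),0)$ is an outer normal, and its second component has the sign of $x_2$. One of the two boundary points satisfies $x_2 > 0$ and $x_1 < \frac{\varepsilon}{2}$. The other satisfies $x_2 < 0$ and $x_1 > \frac{\varepsilon}{2}$, because $\rho(x_2,0) \leq \frac{1}{2} |x_2| < x_1 - x_1^2/\varepsilon$ on the part of the line where $\sigma < x_1 \leq \frac{\varepsilon}{2}$.

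By Lemma \ref{fixed}, the line contains a fixed point $p$. Lemma \ref{comparison}(iii) and Proposition \ref{first.barrier} give
\[0 < p_1 \leq 5g'(\sigma/2), \qquad p_2 = \sigma - p_1.\]
Letting $\sigma \to 0$, we see that the origin is a fixed point. Hence $f(0) = 0$ by Proposition \ref{continuity}. For small $\sigma$, the point $x = 3p_1 e_1$ lies in $\Omega$, and monotonicity gives
\[0 \leq \langle x-p,f(x)-Pp \rangle = 2p_1 f_1(x) - p_1 p_2 - p_2 f_2(x).\]
Since $f_2(x) > 0$, we conclude that $|f(x) - f(0)| \geq \frac{1}{2} p_2 \geq \frac{1}{4} \sigma$. On the other hand, $|x| \leq 15 g'(\sigma/2)$ tends to zero faster than any power of $\sigma$. Therefore, $f$ is not H\"older continuous at the origin.

\section{Failure of continuity}

It remains to prove Theorem \ref{examples}(ii). Let $n \geq 4$, and write $x'' = (x_3,x''')$. For $\sigma \in \R$ and $w = (a,\omega) \in \R \times \R^{n-3}$, we put $\theta = \sigma - 2$ and
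\[\xi(\sigma,w) = \theta^6 - \theta^4 a + a^3 - 31 \, |\omega|^2 \, (\theta^4 + a).\]
A direct calculation gives
\begin{equation}
\label{xi}
\partial_\sigma^2 \xi + \tfrac{1}{2} \Delta_w \xi \leq -(\theta^4 + a) \quad \text{for } a \geq 0.
\end{equation}
We choose three constants in turn:
\begin{itemize}
\item $C_0 > 0$ such that $\partial_\sigma \xi \geq -C_0$ for $\sigma \geq 0$ and $|w| \leq 3$;
\item $\ell > 3$ such that $\xi(\ell,w) > 3C_0(\ell+1)$ for $|w| \leq 3$;
\item $K \geq 1$ such that $\xi \geq 0$ whenever $0 \leq a \leq 3$ and $K|\omega| \leq 4a$.
\end{itemize}
The last choice is possible because $\theta^4 a \leq \frac{2}{3} \theta^6 + \frac{1}{3} a^3$ for $a \geq 0$. Below, constants may depend on these three numbers and on $n$. For small $\eta > 0$, define
\[\Omega = \{x \in \R^n: 1 < x_2 < \ell+1, \ 0 < x_1 < 3C_0 \eta x_2, \ \Lambda(x_2,x'') < 0\},\]
where $\Lambda(x_2,x'') = K|x'''| + x_3^2 \, (1 + \frac{1}{x_2}) - x_3$. This is a bounded convex domain on which $|x''| < 2$. For $0 < \iota \leq \eta$, we put $w = \frac{1}{2} z''$ and
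\[b(z) = \eta \int_{z_1}^{z_2} \xi(\sigma,w) \, d\sigma + \iota q, \qquad U = \{0 \leq z_1 \leq z_2 \leq \ell, \ |w| \leq 3\}.\]

\begin{lemma}
\label{second.admissible}
If $\eta$ is small enough, then $b$ is admissible at each interior point of $U$.
\end{lemma}

\textbf{Proof.}
Suppose that $(Y,t,y'') \in \cO$, and let $J = \int_{z_1}^{z_2} \theta^4 \, d\sigma > 0$. We have $X = \eta \, \xi(z_1,w) + \iota$, $Y = \eta \, \xi(z_2,w) + \iota$, $x''+y'' = 2w$, and
\[x_3 - y_3 = \eta J - \eta q \, (3a^2 - 31|\omega|^2), \qquad x''' - y''' = 62 \eta \, (J+qa) \, \omega.\]
Hence $\frac{1}{2} K|\omega| \leq K|y'''| \leq y_3 \leq (1+O(\eta)) \, a$. This implies $a \geq 0$ and $K|\omega| \leq 4a$. In particular, $X,Y > 0$ and $x_3 \geq \frac{a}{2}$.

Since $Y-X = O(\eta q)$, we have $s-t \geq \frac{q}{2}$. Thus $1 \leq t < s \leq \ell$, and
\[X \leq Y + C_0 \eta q \leq 3C_0 \eta t + 2C_0 \eta \, (s-t) < 3C_0 \eta s.\]
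Moreover,
\begin{align*}
\Lambda(s,x'') - \Lambda(t,y'')
&= K \, (|x'''| - |y'''|) + (x_3-y_3) \Big ( 2a + \frac{2a}{t} - 1 \Big ) - x_3^2 \, \frac{s-t}{st} \\
&\leq -\eta J - \frac{qa^2}{8\ell^2} + C\eta \, (aJ + qa^2).
\end{align*}
As $J \leq Cq$, we have $CaJ \leq \frac{1}{2} J + C'qa^2$. So the right hand side is negative for small $\eta$. Consequently, $(X,s,x'') \in \Omega$.

By (\ref{xi}), we have $\mathcal{L}b \leq -\eta \, (J+qa)$. On the segment $[z,Pz]$, we have $|D^3 b| \leq C\eta$ and
\[|D^2 b| \leq C\eta \, \Big ( a + \max_{[z_1,z_2]} \theta^4 \Big ) \leq C\eta \, \frac{J+qa}{q}.\]
Hence the error term in (\ref{expansion}) is at most $C\eta^2 \, (J+qa)$. This shows that $F(Q+2D^2 b) < 0$. \\

\begin{proposition}
\label{second.barrier}
If $\eta$ is small enough, then $\varphi \leq b$ on $U$.
\end{proposition}

\textbf{Proof.}
Suppose that $\varphi - b$ has a positive maximum on $U$ at a point $z$. Then $q > 0$. We use the facts that $\nabla \psi(z) \in \ctO$ and $\nabla b = O(\eta)$. If $z_1 = 0$, then $\partial_1(\varphi-b) \geq 1 - C\eta > 0$. If $|w| = 3$, then $\langle w,\nabla''(\varphi-b) \rangle \leq 6 - 9 + C\eta < 0$. If $z_2 = \ell$, then $\partial_2(\varphi-b) \leq 3C_0 \eta \, (\ell+1) - \eta \, \xi(\ell,w) < 0$. None of these can happen at a maximum. So $z$ is an interior point, contrary to Lemmas \ref{comparison}(i) and \ref{second.admissible}. \\

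For small $a > 0$, Lemma \ref{fixed} applies to the line $\{x_1+x_2 = 2, \, x'' = (a,0)\}$, with normals $-e_1$ and $e_1 - 3C_0 \eta e_2$. By Lemma \ref{comparison}(iii) and Proposition \ref{second.barrier}, the resulting fixed point satisfies $0 \leq p_1 \leq \eta a^3 + \iota$. Letting $\iota \to 0$ and $a \to 0$, we obtain $u(2e_2) = 0$. Since $\partial_2 u > 0$ in $\Omega$, (\ref{fenchel}) shows that $u$ vanishes on the segment $[e_2,2e_2] \subset \cO$.

Suppose that $f$ extends continuously to $\cO$. Then $u \in C^1(\cO)$, and $f$ is injective on $\cO$ because $Pf$ is an involution. Let $x$ and $x'$ be two points of the segment. We have $f_2(x) = 0$, so (\ref{cone}) shows that the last $n-2$ components of $f(x)$ vanish. It also follows that $f(x)$ is a subgradient of $u$ at $x'$. Since $x' + he_1 \in \cO$ for small $h > 0$, this gives $f_1(x') \geq f_1(x)$. By symmetry, $f$ is constant on the segment. This contradiction proves Theorem \ref{examples}.

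\end{document}
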